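\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\avg}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Almost calibrated singularities]{Almost calibrated singularities in every Hamiltonian isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact embedded almost calibrated Lagrangian in a Calabi--Yau $n$-fold, $n\geq 2$, can be deformed, by a Hamiltonian isotopy supported in an arbitrarily small ball, to an almost calibrated Lagrangian whose mean curvature flow becomes singular. Singularities still form after any $C^1$-small Lagrangian perturbation, and surgery at finitely many singular points does not suffice to continue the flow. In particular, the Thomas--Yau conjecture fails for open sets of embedded spheres in the Eguchi--Hanson space and in K3 surfaces.
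\end{abstract}

\maketitle

\section{Introduction}

Thomas and Yau \cite{TY} proposed mean curvature flow as a way to find special Lagrangians in a Calabi--Yau $n$-fold $(M,g,\omega,\Omega)$, which we take to be complete. An \emph{angle} for an oriented Lagrangian $L$ is a function $\theta:L\to\R$ with
$$\Omega|_L=e^{i\theta}\,\mathrm{vol}_L .$$
One calls $L$ \emph{special} if $\theta$ is constant, and \emph{almost calibrated} if the oscillation of $\theta$ is less than $\pi$. The Thomas--Yau conjecture predicts that the flow of a compact almost calibrated Lagrangian exists for all time and converges to a special Lagrangian, provided a stability condition holds (see Section \ref{sec:TY}). Neves showed that, without a bound on the angle, no condition on the Hamiltonian isotopy class can have this effect.

\begin{theorem}[Theorem A, \cite{Neves}]\label{thm:neves}
Every compact embedded Lagrangian in a compact Calabi--Yau surface is Hamiltonian isotopic to one whose mean curvature flow becomes singular in finite time.
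\end{theorem}

Lotay and Schulze observed that a weak flow may reach the special Lagrangian nevertheless. Following Tsai and Wang \cite{TW}, a minimal submanifold is \emph{strongly stable} if the zeroth order term in its second variation is pointwise positive. An example is the zero section of $T^*S^n$ with the Stenzel metric. We write $|L|$ for the volume of $L$.

\begin{theorem}[Theorem 1.4, \cite{LS}]\label{thm:LS}
A compact, oriented, strongly stable minimal submanifold $\Sigma$ has a tubular neighbourhood $U$ with the following property. Every enhanced Brakke flow starting from an integral cycle in $U$, homologous to $\Sigma$ in $U$ and of mass less than $2|\Sigma|$, converges smoothly to $\Sigma$.
\end{theorem}

They ask what can be learnt about the Lagrangian flow itself in this situation. The examples of Neves are not almost calibrated, so they do not contradict the Thomas--Yau conjecture; see \cite[\S1]{Neves} and \cite[\S1]{Joyce}. For almost calibrated surfaces there are encouraging results. Lotay and Oliveira \cite{LO1} proved a circle-invariant version of the conjecture. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} continued the flow through neck pinches, which are studied further in \cite{Sz}. The almost calibrated singularities found in \cite{LO2,SS} come from symmetric Lagrangians which are unstable or non-compact.

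In a class as simple as that of the zero section of $T^*S^2$ one might therefore hope that almost calibrated flows are smooth, or that generic ones are, or at least that they can be continued by surgery at their singular points. We show that all three statements fail, in every class.

\begin{theorem}\label{thm:main}
Let $L$ be a compact, connected, embedded, almost calibrated Lagrangian in a Calabi--Yau $n$-fold, $n\geq2$, with $\Omega$ normalised so that $\sup\theta_L=-\inf\theta_L$. For every $\kappa>0$ there is a Hamiltonian isotopy, supported in a ball of radius $\kappa$, which takes $L$ to an embedded Lagrangian $L'$ with the following properties.
\begin{itemize}
\item[$(i)$] $|\theta_{L'}|\leq\max\{\sup|\theta_L|,\pi/5\}$, so $L'$ is almost calibrated, and $|L'|<|L|+\kappa$.
\item[$(ii)$] The mean curvature flow of every Lagrangian in some $C^1$-neighbourhood of $L'$ becomes singular before time $\kappa$.
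\item[$(iii)$] None of these flows extends to $[0,\kappa]$ as a flow with surgeries.
\end{itemize}
\end{theorem}

Flows are allowed to be immersed, so a self-intersection does not count as a singularity. Flows with surgeries are defined at the start of Section \ref{sec:parabola}.

If we may choose the special Lagrangian, the angle can be made as small as we wish. This answers a question raised in \cite[\S1]{Neves}.

\begin{theorem}\label{thm:small}
For each $n\geq 2$ there is a flat Calabi--Yau torus $M^{2n}$ with the following property. For every $\alpha>0$ there is an embedded Lagrangian $L'\subset M$ with $|\theta|<\alpha$ which is Hamiltonian isotopic to a connected embedded special Lagrangian (depending on $\alpha$) and satisfies $(ii)$ and $(iii)$ of Theorem \ref{thm:main} with $\kappa=\alpha$.
\end{theorem}

\begin{remark}
We do not determine the blow-ups of these singularities, and we do not claim that $\pi/5$ is optimal.
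\end{remark}

Both theorems come from a perturbation of the special Lagrangian parabola $w^2=\eps^2z$, which appears as a possible singularity model in \cite{LLS}. Away from a thin ridge, the perturbed surface contains a long annulus of the holomorphic curve $zw^2=\eps^2$. The ridge keeps the surface embedded, but the flow erases it almost at once. The flow then tries to fill the annulus holomorphically. This is impossible, because $\oint w^2\,dz\neq0$ violates the moment condition for boundaries of holomorphic curves \cite{HL}. The idea that a smooth flow can pass from embedded Lagrangians to immersed ones which are bound to become singular is due to Neves \cite{Neves} and Joyce \cite[\S3]{Joyce}. Our proof uses neither symmetry nor Floer theory.

Theorems \ref{thm:main} and \ref{thm:small} are proved in Section \ref{sec:parabola}. Their consequences for the Thomas--Yau conjecture and for flows through singularities are given in Section \ref{sec:applications}.

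\section{Perturbation of the parabola}\label{sec:parabola}

Write $\Box=\partial_t-\Delta$ for the heat operator along a Lagrangian mean curvature flow $L_t$. Then $\Box\theta=0$, and $\Box\varphi=\partial_t\varphi-\mathrm{tr}_{L_t}\mathrm{Hess}\,\varphi$ for an ambient function $\varphi$.

A \emph{flow with surgeries} on $[0,T]$ consists of a finite set $\cS\subset M\times(0,T]$ and a smooth Lagrangian mean curvature flow $L_t$ with $|\theta|\leq\pi$, which stays in a compact set and whose space-time track is properly immersed in $(M\times[0,T])\setminus\cS$. For each $(p,t_*)\in\cS$ we require:
\begin{itemize}
\item[(S1)] the curvature at times $t<t_*$ is unbounded in every neighbourhood of $(p,t_*)$;
\item[(S2)] $\sup_t|L_t\cap B_r(p)|\to0$ as $r\to0$.
\end{itemize}
The topology may thus change in any way, but only at singular points. A smooth flow with $|\theta|\leq\pi$ is the case $\cS=\emptyset$. By (S2), integrals of bounded continuous functions over $L_t$ are continuous in $t$. The maximum principle also remains valid, by Lemma \ref{lem:max}.

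On $\C^n$, with coordinates $x_j+iy_j$ and its standard structure, put
$$z=x_1+ix_2,\quad w=y_1-iy_2,\quad x'=(x_3,\dots,x_n),\quad y'=(y_3,\dots,y_n),$$
and $dx'=dx_3\wedge\dots\wedge dx_n$. When $n=2$ the primed variables are absent, and
$$dz\wedge dw=\omega-i\im\Omega,\qquad \tfrac i2(dz\wedge d\bar z+dw\wedge d\bar w)=\re\Omega .$$
Hence the action of $\mathrm{SU}(2)$ on $(z,w)$ preserves the Calabi--Yau structure, and holomorphic curves in $(z,w)$ are special Lagrangian with $\theta=0$. For all $n\geq 2$, the same is true of
$$P_\eps=\{w^2=\eps^2z,\ y'=0\}=\eps^2P_1 .$$

Let $Q\subset\C^n$ be an oriented embedded Lagrangian. We say that $L\subset M$ \emph{contains an $(R,\eta)$-copy of $Q$} if there is a Darboux chart, defined on $B_R\subset\C^n$, in which $g$ and $\Omega$ are $\eta$-close in $C^4$ to the standard ones and $L$ coincides with a normal graph over $Q$ of $C^1$-norm less than $\eta$, with the induced orientation. Our results rest on the following local statement.

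\begin{proposition}\label{prop:local}
For every $\alpha>0$ there are $\eps,R,\eta>0$ and a Hamiltonian isotopy supported in $B_R$ which takes $P_\eps$ to a Lagrangian $Q$ with $|\theta|<\alpha$, such that the following holds. If a compact Lagrangian $L_0$ in a Calabi--Yau $n$-fold contains an $(R,\eta)$-copy of $Q$, then there is no flow with surgeries on $[0,1]$ starting at $L_0$.
\end{proposition}

We need two lemmas. The first measures how far $w$ is from being holomorphic. Throughout, $C$ denotes a constant depending only on $n$, and $\nabla w\cdot\nabla w$ is the complex bilinear product of tangential gradients.

\begin{lemma}\label{lem:planes}
On an oriented Lagrangian plane $\Pi\subset\C^n$ with angle $|\theta|\leq2\pi$,
$$|\nabla w\cdot\nabla w|\leq 2|\theta||\nabla w|+C|\nabla y'|,\qquad |dz\wedge dw\wedge dx'|\leq|\theta|+C|\nabla y'| .$$
\end{lemma}

\begin{proof}
Let $n=2$. Then $dz\wedge dw=-i\sin\theta\,\mathrm{vol}_\Pi$. Moreover $\Pi=e^{i\theta/2}\Pi_0$, where $\Pi_0=\{(z,w)=(p\xi,q\xi):\xi\in\C\}$ with $|p|^2+|q|^2=1$. In the isometric coordinate $\xi$ on $\Pi$ we have $w=\cos(\theta/2)q\xi+\sin(\theta/2)\overline{p\xi}$. Thus $|\nabla w\cdot\nabla w|=4|w_\xi||w_{\bar\xi}|\leq2|\nabla w||\theta|$.

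For $n\geq3$, the component of $\partial/\partial x_j$ normal to $\Pi$ has length $|\nabla y_j|$. So a unitary map within $C|\nabla y'|$ of the identity takes $\Pi$ to a plane containing $\partial/\partial x_3,\dots,\partial/\partial x_n$. That plane is a product, and the inequalities follow from the case $n=2$.
\end{proof}

The second lemma provides the potential of $Q$. Write $z=\zeta^2$ and $\zeta=a+ib$. We regard an odd function $F$ of $\zeta$ as a two-valued function of $z$, and write $\Delta_z$ for the Laplacian in $z$. The graph of $dF$ is given by
$$w=v[F]:=2\partial_zF=\zeta^{-1}\partial_\zeta F .$$
For $F_1=\frac23\re\zeta^3$ we have $v[F_1]^2=z$, while $v[-2\re\zeta]^2=1/z$. Constants $C_\rho$ may depend on $\rho$.

\begin{lemma}\label{lem:potential}
For $0<\rho<1/10$ there are a smooth odd function $E$, a compact interval $I\subset(0,\infty)$ and, for each $0<\delta<1$, a smooth odd function $G$ such that:
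\begin{itemize}
\item[$(i)$] $E=F_1/\rho$ near $0$, $E=-2\re\zeta$ for $\rho\leq|z|\leq25$, and $E=F_1$ outside a compact set;
\item[$(ii)$] $|v[E]|\leq C|z|^{1/2}+C\max\{|z|,\rho\}^{-1/2}$ and $|\Delta_zE|\leq C\rho^{-3/2}$;
\item[$(iii)$] $G$ vanishes near $0$, is supported in $\{\dist(z,I)\leq C_\rho\delta\}$, and satisfies $|D^jG|\leq C_\rho\delta^{-j}$ for $j\leq2$;
\item[$(iv)$] for $s\in[0,1]$, the critical points of $E_s=(1-s)E+sF_1$ lie over $I\cup\{0\}$, and the only critical point of $F_s=E_s+(1-s)G$ is $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an even cut-off function $\chi$, non-increasing on $[0,\infty)$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. We have $F_1=am_1$ with $m_1=\frac23a^2-2b^2$. Put $\chi_{\rm in}=\chi(a/\sqrt\rho)\chi(b/\sqrt\rho)$, $\chi_{\rm out}=\chi(a/20)\chi(b/40)$ and
$$E=am,\qquad m=-2+\chi_{\rm in}(2+m_1/\rho)+(1-\chi_{\rm out})(2+m_1).$$
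Then $(i)$ holds. For $|z|\leq25$ we have $E(\zeta)=\sqrt\rho\,\hat E(\zeta/\sqrt\rho)$ with $\hat E$ independent of $\rho$, and elsewhere $E$ itself is independent of $\rho$. This gives $(ii)$.

Let $b>0$. We have $\partial_bm_1<0$, while $2+m_1/\rho>0$ on $\spt\chi_{\rm in}$ and $2+m_1<0$ on $\spt\partial_b\chi_{\rm out}$. Therefore $\partial_bm\leq0$. Equality requires $\chi_{\rm in}=0$ and $\chi_{\rm out}=1$, and then $dE=-2\,da$. By symmetry,
\begin{equation}\label{eq:signs}
ab\,\partial_bE\leq0\ \text{ and }\ dE\neq0\quad\text{if }ab\neq0,\qquad \partial_aE(0,b)<0\quad\text{if }b\neq0 .
\end{equation}
The last inequality holds because $m$ is a convex combination of $-2$, $m_1/\rho$ and $m_1$.

The derivative $\partial_aE(a,0)$ is positive for small $a\neq0$ and equals $2a^2$ for large $|a|$. We can therefore choose an odd $k\in C_c^\infty(\R\setminus\{0\})$, non-negative for $a>0$, with $\partial_aE(a,0)+k'(a)>0$ for all $a\neq0$. Let $I$ contain $\{a^2:a\in\spt k\}$. Let $\beta$ be even and supported in $[-1,1]$, with $\beta(0)=1$ and $\beta'<0$ on $(0,1)$. The ridge is
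$$G=k(a)\beta(b/\delta),$$
and it satisfies $(iii)$. For $ab\neq0$ we have $ab\,\partial_bG\leq0$. Equality requires $G=0$, and then $dG=0$ since $aG\geq0$. Hence $E+G$ also satisfies \eqref{eq:signs}, and $\partial_a(E+G)(a,0)>0$ for $a\neq0$. The function $F_1$ satisfies all these sign conditions strictly, so $(iv)$ follows by taking convex combinations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We choose $\rho$, $\delta$ and $\eps$ in this order, each small in terms of the earlier ones. By $o(1)$ we mean a quantity which, for fixed $\rho$, tends to zero when first $\eps\to0$ and then $\delta\to0$, uniformly in $x'$ and over all the flows considered. Put $\ell=\eps^{-3}$ and $R=\eps^{-4}$. Finally, take $\eta$ so small that the errors made below by replacing the ambient structure with the standard one, and $L_0$ with $Q$, are at most $\eps^{10}$.

\smallskip
\emph{Step 1: the Lagrangian $Q$.} Let $s=s(x')\in[0,1]$ be a fixed smooth function of $x'/\ell$, equal to $0$ for $|x'|\leq\ell$ and to $1$ for $|x'|\geq2\ell$. When $n=2$ this means $s=0$. Let $Q$ be the two-valued graph of $d(\eps F_{s(x')})$, parametrised by $(\zeta,x')$:
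$$z=\zeta^2,\qquad w=\eps v[F_s],\qquad y'=\eps\,\partial_{x'}F_s .$$
Near $\zeta=0$ the function $v[F_s]$ is a positive multiple of $\zeta$, so this is a Lagrangian immersion. It is injective because $v[F_s]$ is odd and vanishes only at $0$. It agrees with $P_\eps$ outside a compact set.

Deforming $s$ linearly to $1$ gives an isotopy of embedded Lagrangians from $Q$ to $P_\eps$, generated by compactly supported functions. It therefore extends to a Hamiltonian isotopy supported in $B_R$. Since $F_s$ is harmonic near $\zeta=0$, we have on $Q$, for fixed $\rho$ and $\delta$,
\begin{equation}\label{eq:initial}
\theta=\eps\Delta_zF_s+O(\eps^2),\qquad y'=O(\eps^4).
\end{equation}
In particular $|\theta|<\alpha$ for small $\eps$. We now assume that the flow $L_t$ exists on $[0,1]$, and work in the chart.

\smallskip
\emph{Step 2: barriers.} Set $W=w/\eps$, $\Theta=\theta/\eps$, $Y=y'/\eps^3$ and $Z=(W,\Theta,Y)$. By Lemma \ref{lem:planes},
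\begin{equation}\label{eq:evolution}
|\Box Z|\leq\eps,\qquad |\Box(W^2)|\leq C(1+|Z|)(1+|\nabla Z|).
\end{equation}
Differential inequalities for moduli such as $|Z|$ are understood by approximating with $(\sigma+|Z|^2)^{1/2}$.

Let $X_0=(0,x_0')\in\R^n$ with $|x_0'|\leq3\ell$, let $\psi(X)=(1+|X-X_0|^2)^{1/2}$, and let $B$ be the ball about $X_0$ of radius $1/\eps$ or $1/(2\eps)$. We have $\Box e^{\psi+Ct}\geq1$, and $|Z|\leq C\eps^{-4}\leq e^\psi$ on $\partial B$. By the maximum principle, for $K\geq1$,
\begin{equation}\label{eq:growth}
|Z|\leq Ke^\psi\text{ on }L_{t_0}\cap B\quad\Longrightarrow\quad|Z|\leq CKe^\psi\text{ on }L_t\cap B\text{ for }t\geq t_0 .
\end{equation}
The same holds for $Y$ alone. Taking $t_0=0$, we obtain
\begin{equation}\label{eq:crude}
|Z|\leq C_\rho\delta^{-2}e^\psi,\qquad|Y|\leq Ce^\psi\qquad\text{on }B_{1/\eps}(X_0).
\end{equation}
By the \emph{flow over} a set $N\subset\R^n$ we mean its part in $N\times\{|y|<1\}$. If $z$ is bounded and $|x'|\leq3\ell$ on $N$, then \eqref{eq:crude} with $x_0'=x'$ shows that $y=O(\eps)$ on this part. So it projects properly to $N$, away from $\cS$.

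We also need local barriers. Let $\tau\leq r^2\leq1$ and $c\geq 0$. Suppose that $0\leq u\leq K$ and $\Box u\leq c$ in a ball $B_{2r}(X_1)$ for $t\in[t_0,t_0+\tau]$. Then, in $B_r(X_1)$ and for these times,
\begin{equation}\label{eq:local}
u\leq\sup_{L_{t_0}\cap B_{2r}(X_1)}u+c\tau+CKe^{-r/\sqrt\tau}.
\end{equation}
This follows by comparison with the supersolution
$$K\exp\Big(\frac{r}{\sqrt\tau}\Big(\frac{|X-X_1|^2}{r^2}-4\Big)+\frac{C(t-t_0)}\tau\Big).$$
Suppose instead that $|Z|\leq A$ in the same region, where $A\geq1$, and let $q_0\in\C$ with $|q_0|\leq A^2$. By \eqref{eq:evolution}, the function $u=|W^2-q_0|+\sqrt\tau|Z|^2$ satisfies
$$\Box u\leq CA(1+|\nabla Z|)-2\sqrt\tau|\nabla Z|^2\leq CA^2/\sqrt\tau .$$
Hence \eqref{eq:local} gives, in $B_r(X_1)$,
\begin{equation}\label{eq:square}
|W^2-q_0|\leq\sup_{L_{t_0}\cap B_{2r}(X_1)}|W^2-q_0|+CA^2\sqrt\tau/r .
\end{equation}

\smallskip
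\emph{Step 3: the ridge disappears.} The functions $v[E_s]^2$ and $|\Delta_zE_s|$ are single-valued functions of $(z,x')$, uniformly continuous for bounded $z$. Put $t_1=\delta^{1/4}$. We claim that at time $t_1$
\begin{equation}\label{eq:claim1}
|W^2-v[E_s]^2|\leq o(1),\qquad|\Theta|\leq|\Delta_zE_s|+o(1)
\end{equation}
over any region where $z$ is bounded in terms of $\rho$ and $|x'|\leq3\ell$, and that
\begin{equation}\label{eq:claim2}
|Z|\leq C\rho^{-3/2}e^\psi\qquad\text{on }B_{1/(2\eps)}(X_0).
\end{equation}

Let $\cI=I\times\{|x'|\leq2\ell\}\subset\R^n$. Fix $d=d(\rho)<1/10$ with $\dist(0,I)>10d$, and let $N_j$ be the $jd$-neighbourhood of $\cI$ in $\R^n$.

Consider first a point $X_1\in\C^n$ at distance at least $d$ from $\cI$, and let $r\leq d/8$. For small $\delta$ the ball $B_{4r}(X_1)$ misses the ridge, so the initial values there are given by $E_s$. Since $\delta^{-2}e^{-r/\sqrt{t_1}}\to0$, the estimates \eqref{eq:crude} and \eqref{eq:local} show that in $B_{2r}(X_1)$, for $t\leq t_1$, the functions $|Z|$ and $|\Theta|$ exceed their initial suprema over $B_{4r}(X_1)$ by at most $o(1)e^\psi$. For bounded $z$ we may then apply \eqref{eq:square} with $A=C_\rho$. As $r$ is arbitrarily small, this proves \eqref{eq:claim1} and \eqref{eq:claim2} at such points, for all $t\leq t_1$.

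Over $N_8$ choose the branch $\zeta=\sqrt z$. By Lemma \ref{lem:potential} $(iv)$ we have $|v[E_s]|\geq1/C_\rho$ on the collar $N_8\setminus N_1$. By what we have just proved, for $t\leq t_1$ the flow over the collar is a disjoint union of two sheets, on which $W=\pm v[E_s]+o(1)$. Each starts as a graph of slope $O(\eps)$. Lemma \ref{lem:pseudo} shows that over $N_7\setminus N_2$ there is no point of $\cS$ and the tangent planes are nearly horizontal.

Let $D$ be a smooth convex domain with $N_5\subset D\subset N_6$. Until a point of $\cS$ appears over $D$, time is a proper submersion on the space-time track over $\overline D$ and on its lateral boundary. The track is therefore a product, and so it consists of two sheets, although their images may cross. Lemma \ref{lem:pseudo} now shows that no point of $\cS$ appears over $D$ up to time $t_1$, and that the curvature over $N_5$ is at most $Ct^{-1/2}$. Moreover, the tangent planes over $N_4$ converge uniformly to $\R^n$ as $\eps\to0$. For very small times this follows from the same lemma, and for later times from the curvature bound and $y=O(\eps)$.

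Let $\chi_I(z)$ be a cut-off function equal to $1$ within distance $4d$ of $I$ and supported within distance $5d$. Define ambient functions by the heat flow of the $z$-plane:
$$V=e^{t\Delta_z}\big(\chi_Iv[F_s]\big),\qquad V'=e^{t\Delta_z}\big(\chi_I\Delta_zF_s\big).$$
Their $x'$-derivatives are $O(1/\ell)$. Hence $\Box V$ and $\Box V'$ tend to zero over $N_4$ as $\eps\to0$. We apply \eqref{eq:local} on each sheet to $|W\mp V|$ and $|\Theta\mp V'|$, with $r=d$ and $K=C_\rho\delta^{-2}$. By \eqref{eq:initial}, this gives
$$W=\pm V+o(1),\qquad\Theta=\pm V'+o(1)\qquad\text{over }N_2 .$$
Since $\|G\|_{L^1}\leq C_\rho\delta$, the ridge contributes at most $C_\rho\delta t_1^{-2}=C_\rho\delta^{1/2}$ to $V$ and $V'$ at time $t_1$. At that time, therefore, $V=v[E_s]+o(1)$ and $V'=\Delta_zE_s+o(1)$ on $N_2$. Together with the bound for $Y$ in \eqref{eq:crude}, this proves the claim.

\smallskip
\emph{Step 4: the residue.} Put $\tau=\rho^{1/4}$. From now on $t\in[t_1,t_1+\tau]$ and $|x'|\leq\ell/2+1$, so $s=0$. By \eqref{eq:growth} and \eqref{eq:claim2} we have $|Z|\leq C\rho^{-3/2}$ over $\{|z|\leq5\}$. At time $t_1$, over $\{\frac14\leq|z|\leq5\}$, we have $W^2=1/z+o(1)$ and $\Theta=o(1)$. Apply \eqref{eq:local} with $r=\frac18$, and then \eqref{eq:square} with $r=\rho^{1/16}$. For small $\rho$, and $|x'|\leq \ell/2$, we obtain
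\begin{gather}
|Z|\leq C,\quad|\Theta|\leq\rho\qquad\text{over }\{\tfrac12\leq|z|\leq4\},\label{eq:ann1}\\
|W^2-1/z|\leq C\rho^{1/16}\qquad\text{over }\{1\leq|z|\leq2\}.\label{eq:ann2}
\end{gather}

Let $\vartheta(x')=\chi(|x'|/\ell)$, with $\chi$ as in Lemma \ref{lem:potential}. Let $\varphi$ be the product of $\vartheta$ and a fixed cut-off function of $|z|$ which equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. Write
$$\avg u=\ell^{2-n}\int_{L_t\cap\{|y|<1\}}u\varphi^2 .$$
The local volume estimate \cite[Ch.~4]{Ecker} gives $|L_t\cap B_{10}(X_0)|\leq C$ on $[0,1]$, so the flow over $\spt\varphi$ has volume at most $C\ell^{n-2}$. For $u\geq0$, integration by parts gives
$$\frac d{dt}\int u\varphi^2\leq\int\varphi^2\,\Box u+\int u\big(\mathrm{tr}_{L_t}\mathrm{Hess}\,\varphi^2+4|d\varphi|^2\big).$$
Consequently, at all non-singular times in $[0,1]$,
\begin{equation}\label{eq:integral}
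\frac d{dt}\avg u\leq\avg{\Box u}+C\sup_{2\leq|z|\leq3}u+C\eps\sup u,
\end{equation}
where the suprema are taken over $\spt\varphi$.

Apply this first on $[0,t_1]$ to smooth functions of $z$. By approximation, for any continuous $u(z)\geq0$ depending only on $\rho$, we find $\avg u\leq C\int_{|z|\leq3}u+o(1)$ at time $t_1$. Lemma \ref{lem:potential} gives
$$\int_{|z|\leq3}|v[E]|^3\leq C,\qquad\int_{|z|\leq3}|\Delta_zE|\leq C\rho^{1/2}.$$
By \eqref{eq:claim1}, the same bounds hold for $\avg{|W|^3}$ and $\avg{|\Theta|}$ at time $t_1$. Now apply \eqref{eq:integral} on $[t_1,t_1+\tau]$ to $|W|^3$, $|\Theta|$ and $|W|^2+|Y|^2$, using \eqref{eq:evolution} and \eqref{eq:ann1}. We obtain
$$\avg{|W|^3}\leq C,\qquad\avg{|\Theta|}\leq C\rho^{1/2},\qquad\int_{t_1}^{t_1+\tau}\avg{|\nabla W|^2+|\nabla Y|^2}\,dt\leq C .$$

Fix a non-singular time at which the last integrand is at most $C/\tau$. Let $J$ be the norm of $dz\wedge dW\wedge dx'$ on $L_t$. Clearly $J\leq C|\nabla W|$, and Lemma \ref{lem:planes} gives $J\leq|\Theta|+C\eps(1+|\nabla Y|)$. By H\"older's inequality,
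\begin{equation}\label{eq:holder}
\avg{|W|J}\leq\big(\avg{|W|^3}\avg J\avg{J^2}\big)^{1/3}\leq C(\rho^{1/2}/\tau)^{1/3}=C\rho^{1/12}.
\end{equation}
Let $f$ be a cut-off function of $|z|$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Apply Stokes' theorem to $f\vartheta^2W^2\,dz\wedge dx'$ on $L_t\cap\{|y|<1\}$. This gives
$$\ell^{2-n}\Big|\int\vartheta^2W^2\,df\wedge dz\wedge dx'\Big|\leq2\avg{|W|J}.$$
By \eqref{eq:ann2}, replacing $W^2$ with $1/z$ changes the left-hand side by at most $C\rho^{1/16}$. The resulting form is pulled back from $\R^n$. The projection has degree two at time $0$, and hence at all times. Since $\int_\C z^{-1}df\wedge dz=-2\pi i$, the left-hand side becomes $4\pi\ell^{2-n}\int\vartheta^2dx'$, a positive constant depending only on $n$. By \eqref{eq:holder},
$$1\leq C\rho^{1/16}+C\rho^{1/12},$$
which is false for small $\rho$.
\end{proof}

It remains to place a large piece of the parabola inside a given Lagrangian. The map $(z,w)\mapsto(-w,z)$ lies in $\mathrm{SU}(2)$ and takes $P_1$ to $P'=\{w=z^2,\ y'=0\}$, which is the graph of the differential of $\frac13\re z^3$. This function can be cut off without making the angle large.

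\begin{lemma}\label{lem:saddle}
For every $R'>0$ there is $u\in C_c^\infty(\R^n)$, equal to $\frac13\re z^3$ for $|x|\leq R'$, such that the graph of $du$ has $|\theta|<\pi/5$.
\end{lemma}

\begin{proof}
Let $n=2$ and $z=re^{i\phi}$. Consider $u=r^2\mu(r)\cos3\phi$ with $\mu>0$, and put $\gamma=2+r\mu'/\mu$. Then
\begin{align*}
\Delta u&=\mu(\gamma^2-9+r\gamma')\cos3\phi,\\
-\det D^2u&=\mu^2\big((\gamma^2-\gamma+r\gamma')(9-\gamma)\cos^23\phi+9(\gamma-1)^2\sin^23\phi\big).
\end{align*}
If the coefficient of $\cos^23\phi$ is positive, then $|\theta|<\pi/2$ and
$$|\tan\theta|=\frac{|\Delta u|}{1-\det D^2u}\leq\frac{|9-\gamma^2-r\gamma'|}{2\sqrt{(\gamma^2-\gamma+r\gamma')(9-\gamma)}} .$$
For $\gamma'=0$ and $\gamma\in[2,3]$ the right-hand side is at most $5/(2\sqrt{14})<\tan(\pi/5)$. It therefore stays below $\tan(\pi/5)$ if $|r\gamma'|$ is small and $\gamma\in[\gamma_0,3]$, for some $\gamma_0<2$.

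Take $\mu=r/3$, so that $\gamma=3$, for $r\leq R'$. Then let $\gamma$ decrease slowly in $\log r$ to $\gamma_0$ and remain there. For large $r$ the function $u$ is homogeneous of degree $\gamma_0<2$, so we can cut it off in a distant annulus on which its Hessian stays arbitrarily small.

The same bounds hold for $cu$ whenever $c\in[0,1]$. For $n\geq3$ it thus suffices to multiply $u$ by a slowly varying cut-off function of $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:local} with $\alpha=\pi/5$, and rotate by $(z,w)\mapsto(-w,z)$, so that $P_\eps$ becomes $\eps^2P'$. By Lemma \ref{lem:saddle} and scaling, there is a compactly supported exact graph with $|\theta|<\pi/5$ which agrees with $\eps^2P'$ in $B_R$. Applying the isotopy of the proposition to it gives a Lagrangian $\Gamma$ with $|\theta|<\pi/5$ which agrees with the rotated $Q$ in $B_R$. It is the image of $\R^n$ under a compactly supported Hamiltonian isotopy.

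Choose $p\in L$ with $\theta(p)=0$. Take a Darboux chart centred at $p$ in which $L$ is $\R^n$, and $g$ and $\Omega$ are standard at the origin. Define $L'$ by replacing $\R^n$ with $\lambda\Gamma$. As $\lambda\to0$, the ambient structure rescaled by $1/\lambda$ converges smoothly on compact sets to the standard one. Hence $(i)$ holds for small $\lambda$. Moreover, after rescaling, $L'$ and all Lagrangians $C^1$-close to it contain an $(R,\eta)$-copy of $Q$. So none of them admits a flow with surgeries on $[0,\lambda^2]$. This proves $(iii)$, and also $(ii)$, because a smooth flow preserves the bound $|\theta|\leq\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $n=2$. Take an abelian surface $\C^2/\Lambda$ with holomorphic coordinates $(z,w)$, and give it the flat Calabi--Yau structure above. Choose sections $h_1$ of a very ample line bundle and $h_2$ of its square, whose zero sets are smooth and meet transversally. By Bertini's theorem, $C_\lambda=\{h_1^2=\lambda h_2\}$ is smooth for all small $\lambda>0$. It is connected, being ample, and it is special Lagrangian.

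At a common zero we may assume, after an $\mathrm{SU}(2)$ rotation, that $h_1$ and $h_2$ have linear parts $w$ and $c_1z+c_2w$ with $c_1\neq0$. The rescalings $\lambda^{-1}C_\lambda$ about this point converge smoothly on compact sets to $\{w^2=c_1z+c_2w\}$. This is $P_\eps$ up to a translation, an $\mathrm{SU}(2)$ rotation and a dilation. Apply the correspondingly transformed isotopy of Proposition \ref{prop:local} to $C_\lambda$. For small $\lambda$ the result has $|\theta|<\alpha$ and, after rescaling, contains an $(R,\eta)$-copy of $Q$. We conclude as before. For $n\geq3$, first take the product with a flat special Lagrangian $T^{n-2}\subset T^{2n-4}$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The Thomas--Yau conjecture}\label{sec:TY}
We use the formulation of \cite[Conjecture 7.3]{TY} given in \cite[\S1]{Neves}. Write $\phi(L)$ for the phase of $\int_L\Omega$. An almost calibrated $L'$ is \emph{flow-stable} if one of the conditions
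$$[\phi(L_1),\phi(L_2)]\not\subset(\inf\theta_{L'},\sup\theta_{L'}),\qquad|L'|\leq\Big|\int_{L_1}\Omega\Big|+\Big|\int_{L_2}\Omega\Big|$$
holds whenever $L'$ is Hamiltonian isotopic to a connected sum $L_1\#L_2$ of almost calibrated Lagrangians. The conjecture asserts long-time existence and convergence of the flow for flow-stable $L'$.

Let $L$ be a compact, connected, embedded special Lagrangian with $\theta=0$, and suppose that every compact oriented Lagrangian in $M$ is homologous to an integer multiple of $L$. Let $L'$ be given by Theorem \ref{thm:main}, with $\kappa<|L|$. In any decomposition as above, $[L_j]=k_j[L]$ with $k_j\neq0$ and $k_1+k_2=1$. One $k_j$ is then negative, so one of the two phases is an odd multiple of $\pi$, and $|k_1|+|k_2|\geq3$. Thus $L'$, and every nearby Lagrangian in its Hamiltonian isotopy class, satisfies both conditions. All of them are counterexamples to the conjecture.

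This applies to the zero section of $T^*S^n$ with the Stenzel metric for every $n\geq2$; for $n=2$ this is the Eguchi--Hanson space. For a compact example, take a K3 surface whose Picard group is generated by a smooth rational curve $L$. Give it a Ricci-flat K\"ahler metric and a normalised holomorphic $2$-form $\sigma$, and rotate the complex structure so that $\omega=\re(e^{i\beta}\sigma)$. Then $L$ is special Lagrangian. For all but countably many $\beta$, the only integral classes on which $\omega$ vanishes are those on which $\sigma$ vanishes, namely the multiples of $[L]$.

\subsection{Flows through singularities}
Let $L$ be a compact, connected, strongly stable special Lagrangian. For small $\kappa$, the Lagrangian $L'$ of Theorem \ref{thm:main} satisfies the hypotheses of Theorem \ref{thm:LS}. Every enhanced Brakke flow starting at $L'$ therefore converges smoothly to $L$. By Theorem \ref{thm:main} $(iii)$, none of them is a Lagrangian flow with surgeries, although $L'$ is embedded, has $|\theta|\leq\pi/5$, and is as close to $L$ as we like in $C^0$ and in volume.

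This does not contradict the programme of Joyce \cite{Joyce}, who allows a neck to be opened at a double point while the immersed flow is still smooth. That operation violates (S1), which we used only in Step 3 to keep the two sheets from joining. Our result shows that something of this kind is needed. An almost calibrated flow from $L'$ on $[0,\kappa]$ which is smooth outside finitely many space-time points and satisfies (S2) must undergo surgery at a point where its curvature had remained bounded.

\appendix

\section{Local estimates for flows with surgeries}

The following two facts are standard for smooth flows. We prove them in the form used above, in a chart where the metric is sufficiently close in $C^4$ to the Euclidean one.

\begin{lemma}\label{lem:max}
Let $u$ be a bounded function with $\Box u\leq0$ on the part of a flow with surgeries in $B\times[t_0,T]$, where $B$ is a ball and $T\leq 1$. If $u\leq0$ at time $t_0$ and on $\partial B$, then $u\leq0$.
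\end{lemma}

\begin{proof}
By induction over the singular times, we may assume that $u\leq0$ up to a singular time $t_*$. For $(p,t_*)\in\cS$, small $\sigma>0$ and $t\geq t_*$, put
$$h_\sigma=\Big(\frac\sigma{t-t_*+\sigma}\Big)^{1/4}\exp\Big(-\frac{|X-p|^2}{8(t-t_*+\sigma)}\Big).$$
In the Euclidean metric,
$$\frac{\Box h_\sigma}{h_\sigma}\geq\frac{n-1}{4(t-t_*+\sigma)}+\frac{|X-p|^2}{16(t-t_*+\sigma)^2},$$
so $h_\sigma$ is a supersolution for nearby metrics as well. Subtract from $u$ the sum of these functions over all such $p$, multiplied by $1+\sup|u|$. The result is negative near each $(p,t_*)$. By the usual maximum principle it stays non-positive until the next singular time. Now let $\sigma\to0$.
\end{proof}

The second fact is pseudolocality; compare \cite[Theorem 1.5]{INS}. A \emph{sheet} is an open and closed subset of the part of the space-time track under consideration.

\begin{lemma}\label{lem:pseudo}
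For every $\nu>0$ there is $\sigma>0$ with the following property. Let $X\in\R^n$, $r\leq1$ and $T\leq\sigma^2r^2$, and let the metric be $\sigma$-close to the Euclidean one. Suppose that a flow with surgeries is, in $B_r(X)\times[0,T)$, a finite disjoint union of sheets, each starting as a graph over $\R^n$ of slope at most $\sigma$. Then $\cS$ does not meet $B_{\sigma r}(X)\times(0,T]$. In this region the curvature is at most $Ct^{-1/2}$ and the tangent planes are $\nu$-close to $\R^n$.
\end{lemma}

\begin{proof}
The localised form of Huisken's monotonicity formula \cite{Huisken}, \cite[Ch.~4]{Ecker} applies to each sheet, and by (S2) it remains valid across $\cS$. At points of $B_{2\sqrt\sigma r}(X)$ and scales at most $\sqrt\sigma r$, it bounds the Gaussian density ratios of each sheet by a number which tends to $1$ as $\sigma\to0$.

Every point of $\cS$ has a backward neighbourhood in which the flow is smooth. If the point lies in $B_{2\sqrt\sigma r}(X)\times(0,T]$, White's regularity theorem \cite{White} bounds the curvature of each sheet near it, contrary to (S1). So there is no such point, and White's theorem gives the bound $Ct^{-1/2}$ in $B_{\sqrt\sigma r}(X)$.

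Suppose the last assertion fails at points $(X_j,t_j)$ for a sequence $\sigma_j\to0$. Rescale the relevant sheets by $t_j^{-1/2}$ about $X_j$. A subsequence converges smoothly for positive times to a flow with Gaussian density ratios at most $1$, which is a static plane. The speed is at most $Ct^{-1/2}$, so this plane is the limit of the initial graphs. It is therefore horizontal, a contradiction.
\end{proof}

\end{document}
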